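# Sharp Interface Limit of the Cahn–Hilliard–Navier–Stokes System with Degenerate Mobility and Ginzburg–Landau Potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper identifies the sharp interface limit of the Cahn–Hilliard–Navier–Stokes system with the Ginzburg–Landau potential and the mobility $1-c^2$, for drops of positive mean curvature in two and three dimensions. The limit combines surface diffusion with a porous medium flux on one side of the interface, as Lee, Münch and Süli predicted formally in the absence of flow. Every energy-dissipating weak solution with well-prepared data converges to this limit for as long as the limit is smooth and mean convex, and an algebraic error bound holds. As a consequence, the degenerate mobility does not prevent Ostwald ripening, and the initial ripening rate is computed exactly. The proof uses a relative energy, with no asymptotic expansion and no regularization of the potential or the mobility.

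## 1. Introduction

The Cahn–Hilliard–Navier–Stokes (CHNS) system replaces the interface between two fluids by a layer of width $\varepsilon$. For constant mobility and fixed $\varepsilon$, Liu, Masri and Riviere [21] proved optimal error estimates for a decoupled discontinuous Galerkin scheme with the unmodified Ginzburg–Landau potential. Bounds that are polynomial in $1/\varepsilon$ were recently given for a mixed method [13]. Such results compare a scheme with the diffuse model. To know which two-phase flow is being computed, one also needs the limit of the model as $\varepsilon\to0$. This question is pressing when the polynomial potential is combined with the mobility $1-c^2$, a common choice meant to suppress diffusion through the bulk [1, 12, 17]. The analysis then faces two obstacles: (*i*) weak solutions are not known to be unique or smooth; and (*ii*) the bulk mobility is set by an $O(\varepsilon)$ deviation of $c$ from $\pm1$, which the energy does not detect.

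For constant mobility, convergence with rates was proved for the Cahn–Hilliard equation in [4] and for its coupling with Stokes flow in [3]; see [2] for a recent account. These proofs linearize around a smooth approximate solution. For the mobility $1-c^2$ and logarithmic or obstacle potentials, Cahn, Elliott and Novick-Cohen [6] formally derived motion by surface diffusion, and the same law was long assumed for the polynomial potential. The formal calculations of Dai and Du [8] and of Lee, Münch and Süli [20] contradict this assumption. For solutions with $|c|\le1$ and convex planar drops, the latter authors found an additional bulk flux, of the same order, on one side of the interface. The closest rigorous results are due to Kroemer and Laux, who treat a mobility that vanishes in only one phase [18] and weak–strong uniqueness for surface diffusion [19]. We know of no proof of the prediction in [20], with or without flow.

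The main contribution of this paper is a proof of that prediction and its extension to three dimensions and to Navier–Stokes flow (Theorem 6.1). In particular: (*i*) the estimate covers all weak solutions that satisfy the energy inequality, and convergence of the energy is assumed only at the initial time; and (*ii*) two unequal spherical drops exchange volume at an explicit rate independent of $\varepsilon$, so the model does not converge to surface diffusion (Corollary 7.1). The key step is Theorem 5.6, which uses the dissipation to split the mobility into a surface part and a bulk part. The error functionals follow Fischer, Laux and Simon [11] and Fischer and Hensel [10].

Section 2 presents the diffuse model and Section 3 the limit problem. Weak solutions are discussed in Section 4, and their structure is analyzed in Section 5. The error estimate is proved in Section 6 and applied to ripening in Section 7. A conclusion and an appendix follow.

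## 2. Model problem

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded convex domain with smooth boundary. A vector field is called *tangential* if its normal trace on $\partial\Omega$ vanishes. With $\Phi(c)=\frac14(1-c^2)^2$ and a viscosity $\nu>0$, the system reads

$$\partial_tc+\nabla\cdot(c\mathbf u)=\nabla\cdot(M\nabla\mu),\qquad M=\varepsilon^{-1}(1-c^2),\tag{2.1a}$$
$$\mu=\varepsilon^{-1}\Phi'(c)-\varepsilon\Delta c,\tag{2.1b}$$
$$\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u-\nu\Delta\mathbf u+\nabla p=\mu\nabla c,\qquad\nabla\cdot\mathbf u=0.\tag{2.1c}$$

The velocity vanishes on $\partial\Omega$, the fields $\nabla c$ and $M\nabla\mu$ are tangential, and the initial data are $(c^0,\mathbf u^0)$. The factor $\varepsilon^{-1}$ in $M$ selects the time scale of surface diffusion. All results also hold *without flow*, that is, when the velocities are set to zero and the momentum equations are omitted.

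We write
$$v=1-c^2,\quad \mathbf q=\sqrt2\,\nabla c,\quad q=|\mathbf q|,\quad b=\tfrac12\Phi''(c)=1-\tfrac32v,$$
$$e=\tfrac\varepsilon4(q^2+M^2),\quad E(c)=\int e,\quad \mathbf S=e\mathbf I-\varepsilon\nabla c\otimes\nabla c .$$
Thus $E$ is the free energy, and the flat equilibrium profile satisfies $q=M$. Direct computation gives
$$\mu+cM=-\varepsilon\Delta c,\qquad\varepsilon\nabla M=-\sqrt2\,c\,\mathbf q,\qquad\nabla\cdot\mathbf S=\mu\nabla c,\tag{2.2}$$
$$\tfrac{\varepsilon^2}2\Delta M=c\mu+c^2M-\tfrac\varepsilon2q^2=c\mu+bq+\big(c^2+\tfrac\varepsilon2q\big)(M-q).\tag{2.3}$$

Integrals without a domain are taken over $\Omega$. The norms of $L^2$, $L^j$ and the dual of $H^3(\Omega)$ are $\|\cdot\|$, $\|\cdot\|_j$ and $\|\cdot\|_*$. We set $r^+=\max(r,0)$ and use the ramp $\omega(r)=\min(1,(r-1)^+)$.

## 3. Sharp interface problem

Let $\Gamma(t)=\partial\Omega_+(t)$, $0\le t\le T$, be a smooth family of closed hypersurfaces, possibly disconnected, with $\overline{\Omega_+}\subset\Omega$. Put $\Omega_-=\Omega\setminus\overline{\Omega_+}$ and $\chi=\pm1$ in $\Omega_\pm$. Let $s$ be the signed distance to $\Gamma$, positive in $\Omega_+$, and let $\mathbf n=\nabla s$. On $\Gamma$, the mean curvature and normal velocity are $H=-\Delta s$ and $V=-\partial_ts$, so that $H>0$ for a ball. With $\sigma=\sqrt2/3$, the limit problem is

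$$\nabla\cdot(g\nabla g)=0\ \text{ in }\Omega_-,\qquad g=\sigma H\ \text{ on }\Gamma,\qquad\nabla g\ \text{tangential},\tag{3.1a}$$
$$V=\bar{\mathbf u}\cdot\mathbf n-\sqrt2\,\Delta_\Gamma g+\tfrac12\,g\,\partial_{\mathbf n}g\ \text{ on }\Gamma,\tag{3.1b}$$
$$\partial_t\bar{\mathbf u}+\bar{\mathbf u}\cdot\nabla\bar{\mathbf u}-\nu\Delta\bar{\mathbf u}+\nabla\bar p=g\nabla\chi,\qquad\nabla\cdot\bar{\mathbf u}=0 .\tag{3.1c}$$

The last term of (3.1b) is the bulk flux of [20].

**Definition 3.1.** A *comparison flow* is a pair $(\Gamma,\bar{\mathbf u})$ such that $H>0$ and $\bar{\mathbf u}\in C^1(\overline\Omega\times[0,T])$ is solenoidal, vanishes on $\partial\Omega$, and is smooth on the closure of each phase. It determines the positive solution $g$ of (3.1a), since $g^2$ is harmonic. Its *residual* $\mathrm{res}(t)$ is the $C^2(\Gamma)$ norm of the defect in (3.1b), plus the norm of the defect in (3.1c) as a functional on solenoidal $H^1_0$ fields.

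A piecewise smooth solution of (3.1) with $H>0$ is a comparison flow with zero residual. Indeed, for equal viscosities the jump conditions make $\nabla\bar{\mathbf u}$ continuous. From now on a comparison flow is fixed. Generic constants $C$, including those in $O(\cdot)$, may depend on it and on $\Omega$ and $\nu$, but not on $\varepsilon$.

Choose $r_0>0$ such that $s$ is smooth on $\{|s|\le2r_0\}\subset\Omega$. We use the following smooth fields on $\overline\Omega\times[0,T]$:

- a positive extension of $g$, still denoted by $g$;
- a function $\tilde g$ that equals $g$ on $\Gamma$ and is constant along normals for $|s|\le r_0$;
- an odd nondecreasing function $\vartheta$ of $s$, equal to $s$ near $0$ and to $\pm\vartheta_0$ for $\pm s\ge r_0$;
- the extended normal $\boldsymbol\xi=(1-\vartheta^2/\vartheta_0^2)\mathbf n$;
- the antisymmetric matrix $\mathbf A=\nabla\tilde g\otimes\boldsymbol\xi-\boldsymbol\xi\otimes\nabla\tilde g$ and its divergence $Z_i=\sum_j\partial_jA_{ij}$.

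These satisfy
$$\mathbf A\boldsymbol\xi=|\boldsymbol\xi|^2\nabla\tilde g,\qquad\nabla\cdot\mathbf Z=0,\qquad\nabla\cdot(\mathbf A\nabla f)=-\mathbf Z\cdot\nabla f .\tag{3.2}$$
The choice $f=s$ gives $\mathbf Z\cdot\mathbf n=-\Delta_\Gamma g$ on $\Gamma$. Hence the tangential fields $\mathbf X_0=\sqrt2\,\mathbf Z+\frac12g\nabla g$ and $\mathbf X=\bar{\mathbf u}+\mathbf X_0$ obey
$$\|\mathbf X\cdot\mathbf n-V\|_{C^2(\Gamma)}\le\mathrm{res},\qquad2|\nabla\cdot\mathbf X|=|\nabla\cdot(g\nabla g)|\le C\vartheta^2\mathbb 1_{\Omega_+}.\tag{3.3}$$

Let $\hat c=c+\frac12cv$, so that $\sigma\nabla\hat c=\frac12v\mathbf q$. As in [11], define
$$\begin{aligned}\rho=e-\sigma\boldsymbol\xi\cdot\nabla\hat c&=\tfrac\varepsilon4(q-M)^2+\tfrac v2(q-\boldsymbol\xi\cdot\mathbf q)\\&=\tfrac\varepsilon4|\mathbf q-M\boldsymbol\xi|^2+\tfrac\varepsilon4(1-|\boldsymbol\xi|^2)M^2,\end{aligned}\tag{3.4}$$
$$R=\int\rho,\qquad B=\int|\vartheta||c-\chi|.$$
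Writing $\mathbf q=M\boldsymbol\xi+(\mathbf q-M\boldsymbol\xi)$ for the last bound, we obtain
$$\rho\le2e,\qquad e\le\rho+q,\qquad\vartheta^2e\le C\rho,\qquad|\mathbf S\boldsymbol\xi|\le C\sqrt{e\rho}.\tag{3.5}$$
Finally, set $\lambda(y)=y$ if $d=2$ and $\lambda(y)=y\ln(1/y)$ if $d=3$.

**Lemma 3.2.** *Let $c\in H^1(\Omega)$ with $|c|\le1$ and $E(c)\le C$.*

*(a) For $f\in H^1(\Omega)$, $\int|f||c-\chi|\le C\|f\|_{H^1}\sqrt B$.*

*(b) For every $\kappa\in(0,1)$, $B\le\kappa R+C_\kappa(\|c-\chi\|_*^2+\sqrt\varepsilon)$.*

*(c) There is $C_1\ge1$ such that, if $R+B+\varepsilon^{1/4}\le y$, $y$ is small and $\ell=C_1\sqrt{\lambda(y)}$, then*
$$\frac1\ell\int_{\ell/2<|s|<2\ell}|c-\chi|+\int_{|s|>\ell/2}|c-\chi|\le Cy .$$

The proof is given in Appendix A.

## 4. Existence and properties of weak solutions

If $c\in H^2(\Omega)$ and $|c|\le1$, then $c$ is continuous and $U=\{M>0\}$ is open in $\overline\Omega$. Both $\mathbf q$ and $\mu$ vanish a.e. outside $U$. Integrands that contain $\nabla\mu$ or $1/M$ are extended by zero outside $U$.

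**Definition 4.1.** A *weak solution* consists of a solenoidal $\mathbf u\in C_w([0,T];L^2)\cap L^2(0,T;H_0^1)$ and $c\in C_w([0,T];H^1)\cap L^2(0,T;H^2)$, with $|c|\le1$ and $\nabla c$ tangential, such that $\mu\in H^1_{\rm loc}(U)$ for a.e. $t$. Equations (2.1a) and (2.1c) hold weakly with their initial and boundary conditions, and for all $t$,
$$\tfrac12\|\mathbf u(t)\|^2+E(c(t))+\int_0^t\big(\nu\|\nabla\mathbf u\|^2+D\big)\le F^0,\tag{4.1}$$
where $D=\int M|\nabla\mu|^2$ and $F^0=\frac12\|\mathbf u^0\|^2+E(c^0)$.

Abels, Depner and Garcke [1, Theorem 3.5] construct such a solution for all $\mathbf u^0\in L^2_\sigma(\Omega)$ and $c^0\in H^1(\Omega)$ with $|c^0|\le1$. Their weak flux identity identifies the flux with $-M\nabla\mu$ on $U$, and the Neumann condition passes to the limit from their approximations. The construction without flow is due to Elliott and Garcke [9].

In the rest of this section and in Section 5, we fix a time at which $c\in H^2(\Omega)$, $D<\infty$ and $E(c)\le C$. The first lemma is of the type used for thin films by Bernis [5].

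**Lemma 4.2.** *If $\phi\in H^1(\Omega)$ and $0\le\phi\le q$, then*
$$\int\frac{\phi^2q^2}{M^2}\le C\varepsilon^2\int\Big(|\nabla\phi|^2+\frac{\phi^2}{q^2}|\nabla\mathbf q|^2\Big).\tag{4.2}$$
*In particular, $q^2/M\in L^2(\Omega)$.*

*Proof.* For $a>0$, the function $f(c)=(1+a-c)^{-1}-(1+a+c)^{-1}$ satisfies $f^2\le f'$. Apply the Cauchy–Schwarz inequality to
$$\int f'\phi^2|\nabla c|^2=-\int f\,(2\phi\nabla\phi\cdot\nabla c+\phi^2\Delta c),$$
and let $a\to0$. The limit of $f'$ is at least $v^{-2}$. ∎

This gives a rule for integrating by parts across $\partial U$. If $\mathbf Q\in W^{1,1}_{\rm loc}(U)$ is tangential, $\nabla\cdot\mathbf Q\in L^1(U)$, and $|\mathbf Q|\le f\,(q+M)$ for some $f\in L^2(\Omega)$, then
$$\int_U\nabla\cdot\mathbf Q=0.\tag{4.3}$$
Indeed, $|\nabla\omega(M/a)|\le Cq/(\varepsilon M)$, this gradient is supported in $\{a\le M\le2a\}$, and dominated convergence applies as $a\to0$. All integrations by parts that involve $\nabla\mu$ below are instances of (4.3). For example, if $\boldsymbol\theta$ is a tangential field that is a bounded Lipschitz function of $(x,\mu)$, then
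$$\int\mu\,\boldsymbol\theta\cdot\nabla c=-\int\mathbf S:\nabla\boldsymbol\theta .\tag{4.4}$$

**Lemma 4.3.** *If $F\in H^1(\Omega)$ is nonnegative and bounded by a multiple of $q$, then*
$$\frac{\varepsilon^2}2\int\Big[\nabla F\cdot\nabla q+\frac Fq\big(|\nabla\mathbf q|^2-|\nabla q|^2\big)\Big]+\int bFq\le\varepsilon\int F|\nabla\mu| .\tag{4.5}$$
*Moreover,*
$$\varepsilon^{1/4}\int(q+M)|\nabla\mu|+\int e|\nabla\mu|\le C(1+D).\tag{4.6}$$

*Proof.* Let $\boldsymbol\theta=F\mathbf q/(q+a)$ with $a>0$. By (4.3),
$$\int\boldsymbol\theta\cdot\nabla\mu=\varepsilon\int\Delta c\,\nabla\cdot\boldsymbol\theta+\frac2\varepsilon\int b\,\nabla c\cdot\boldsymbol\theta .$$
For tangential $H^1$ fields, $\int(\Delta c\,\nabla\cdot\boldsymbol\theta-\nabla^2c:\nabla\boldsymbol\theta)$ equals the integral over $\partial\Omega$ of the second fundamental form evaluated at $(\nabla c,\boldsymbol\theta)$ [16, Theorem 3.1.1.1]. It is nonnegative because $\Omega$ is convex. The fields $\boldsymbol\theta$ stay bounded in $H^1$ as $a\to0$, and the limit gives (4.5).

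Let $N=\|q^2/M\|$. Taking $\phi=F=q$ in (4.2) and (4.5) yields $N^2\le C\varepsilon^{-1}+C\varepsilon\sqrt{DN}$, so that $N^2\le C\varepsilon^{-1}(1+D)$. Also $\int M\le C\varepsilon^{-1/2}$ and $e^2/M\le C\varepsilon(q^4/M^2+M^2)$. Now (4.6) follows from the Cauchy–Schwarz inequality. ∎

## 5. Stability

This section describes the states with small $R$ and finite dissipation. We assume that $\varepsilon$ and $B$ are small. Split $\Omega$ into the interfacial layer and the two nearly pure phases:
$$\mathcal I=\{v>\varepsilon^{1/4}\},\qquad\mathcal P_\pm=\{v\le\varepsilon^{1/4},\ \pm c>0\},\qquad\mathcal P=\mathcal P_+\cup\mathcal P_- .$$
Define the relative flux and relative dissipation by
$$\mathbf j=\sqrt M\,\big(\nabla\mu-\mathbb 1_{\mathcal I}\nabla\tilde g-\mathbb 1_{\mathcal P_-}\nabla g\big),\qquad\mathcal D=\|\mathbf j\|^2 .$$
Let $K=\varepsilon^{-1/4}$, and let $k$ be a truncation level with $\|g\|_\infty+4\le k\le K$. Errors are measured by
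$$\Xi=R+\varepsilon^{1/4}(1+D),\qquad\mathcal Z=\Xi+\sqrt{\Xi\mathcal D},\qquad\mathcal Y=\mathcal Z+\mathcal D/k .$$
Constants are independent of $k$ unless they are written $C_k$. Since $\|v\|^2\le C\varepsilon$, we have $|\mathcal I|+\int v\le C\sqrt\varepsilon$. With (4.6), this gives
$$\int(\mathbb 1_{\mathcal I}+v)(K+|\nabla\mu|)\le C\Xi.\tag{5.1}$$

The first lemma is an integrated version of Modica's gradient bound [22].

**Lemma 5.1.** *The following quantities are bounded by $C\Xi$:*
$$\int(q-\boldsymbol\xi\cdot\mathbf q),\quad\int_{\mathcal P}(q+e),\quad\int(c\mu-2K)^+,\quad\int_{\mathcal I}(q-M)^+,\quad\int_{q>2M}q .$$

*Proof.* Take $F=\min(1,Kq)$ in (4.5). The bracket is nonnegative, so (4.6) gives $\int bq\le C\varepsilon^{1/4}(1+D)$. Since $\sqrt2\,b\,\mathbf q=-\nabla(cv)$,
$$\Big|\int b\,\boldsymbol\xi\cdot\mathbf q\Big|\le C\sqrt\varepsilon.\tag{5.2}$$
The first bound follows from $1=b+\frac32v$ and (3.4). The field $\mathbb 1_{\mathcal P}\mathbf q$ is the gradient of a function of $c$ of size $O(\varepsilon^{1/4})$. Hence $|\int_{\mathcal P}\boldsymbol\xi\cdot\mathbf q|\le C\varepsilon^{1/4}$, and the second bound follows from the first and (3.5).

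Next, use (4.4) with $\boldsymbol\theta=\omega(2|\mu|/K)\mu^{-1}\boldsymbol\xi$. By (4.6), its right-hand side is $O(\Xi)$. With the first bound, we get $\int_{|\mu|>K}(q+e)\le C\Xi$. Multiplying the first identity of (2.2) by $\omega(\mu/K)c^+$ then gives
$$\int\omega(\mu/K)\,c^+\mu\le2\int_{\mu>K}e+\varepsilon\int q|\nabla\mu|\le C\Xi .$$
The same argument applies to $(-c,-\mu)$, and the third bound follows.

Finally, take $F=\min(1,(q-M-4K)^+)$ in (4.5). Then $\nabla F\cdot\nabla q\ge\nabla F\cdot\nabla M$, and (2.3) gives
$$\int F\Big[\big(c^2+\tfrac\varepsilon2q\big)(q-M)-c\mu\Big]\le\varepsilon\int q|\nabla\mu| .$$
Where $F>0$ we have $c^2+\frac\varepsilon2q\ge\frac12$. The third bound therefore yields $\int(q-M-5K)^+\le C\Xi$. With (5.1), this proves the fourth bound. The fifth follows from the second and the fourth. ∎

**Lemma 5.2.** *We have*
$$\int_{q>3M}\Big(\frac{q^2}M+\varepsilon\frac{q^4}{M^2}\Big)\le C\Xi .$$

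*Proof.* Let $0\le\zeta_0\le1$ with $|\nabla\zeta_0|\le C/\varepsilon$, and put $\zeta=\zeta_0\,\omega(q/M-1)$. The functions $F=\zeta^8q$ and $\phi=\zeta^5q$ are Lipschitz in $(q,M)$ and belong to $H^1(\Omega)$. By (2.2), $q\nabla\zeta=\beta\nabla q+O(q/\varepsilon)$ with $0\le\beta\le3$. Thus the bracket in (4.5) is at least $\frac12\zeta^8|\nabla\mathbf q|^2-C\varepsilon^{-2}\zeta^6q^2$, while $|\nabla\phi|\le C\zeta^4(|\nabla\mathbf q|+q/\varepsilon)$. With (4.2), we obtain
$$N^2:=\|\phi\|^2+\varepsilon^2\|\nabla\phi\|^2+\|\phi q/M\|^2\le C\int\zeta^6q^2+C\varepsilon\int\zeta^8q|\nabla\mu| .\tag{5.3}$$
On $\{q>2M\}$ we have $\varepsilon q^2\le16\rho$. The choice $\zeta_0=1$ therefore bounds the second term in the lemma.

For the first term, let $\zeta_0=1$ on a ball $Q$ of radius $\varepsilon$, with support in $2Q$. Let $A_Q$ and $D_Q$ be the integrals of $q\mathbb 1_{q>2M}$ and $M|\nabla\mu|^2$ over $2Q\cap\Omega$. The Gagliardo–Nirenberg inequality gives $\|\phi\|_6\le C\varepsilon^{-d/3}N$, and Hölder's inequality gives
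$$\int\zeta^6q^2\le\|\phi\|_6^{6/5}A_Q^{4/5},\qquad\int\zeta^8q|\nabla\mu|\le CD_Q^{1/2}(\varepsilon^{d/2}N)^{1/2}.$$
Inserting these bounds in (5.3), we find
$$\int_{Q\cap\{q>3M\}}\frac{q^2}M\le C\varepsilon^{d/2}N\le CA_Q+C(\varepsilon^{2d+2}D_Q)^{1/3}.$$
Sum over a cover of $\Omega$ by $O(\varepsilon^{-d})$ balls of bounded overlap. By Lemma 5.1 and Hölder's inequality, the total is at most $C\Xi+C(\varepsilon^2D)^{1/3}\le C\Xi$. ∎

Recall that $|\nabla\mu|\le|\mathbf j|/\sqrt M+C$, and note that $e\le CM$ where $q\le3M$. The two lemmas imply, for every measurable set $\mathcal O$,
$$\int_{\mathcal P}q|\nabla\mu|\le C\mathcal Z,\qquad\int\frac{e\rho}M\le C\Xi,\qquad\int_{\mathcal O}\frac{e^2}M\le C\int_{\mathcal O}e+C\Xi .\tag{5.4}$$

We next prove a quantitative Gibbs–Thomson law.

**Lemma 5.3.** *We have*
$$\int(q+e)\min(1,|\mu-g|^2)\le C\mathcal Z,\qquad\int_{|\mu|>k}e\,\Big(1+\frac{|\nabla\mu|}k\Big)\le C\mathcal Y .$$

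*Proof.* Let $\tilde\mu=\mu-\tilde g$ and $\tau=\tilde\mu/(1+\tilde\mu^2)$, and take $\boldsymbol\theta=\tau\boldsymbol\xi$ in (4.4). Since $|\nabla\tau|\le|\mathbf j|/\sqrt M+C\mathbb 1_{\mathcal P}$, the term $\int\nabla\tau\cdot\mathbf S\boldsymbol\xi$ is $O(\mathcal Z)$ by (3.5), (5.4) and Lemma 5.1. Both $\sigma\nabla\cdot\boldsymbol\xi+\tilde g$ and $\boldsymbol\xi\cdot(\nabla\boldsymbol\xi)\boldsymbol\xi$ are $O(|\vartheta|)$, so
$$-\mathbf S:\nabla\boldsymbol\xi=\tilde g\,\boldsymbol\xi\cdot\nabla\hat c+O(\sqrt{e\rho}).$$
Consequently,
$$\int\tau\tilde\mu\,\boldsymbol\xi\cdot\nabla c\le\frac12\int\tau\tilde g\,\boldsymbol\xi\cdot\nabla(cv)+C\int|\tau|\sqrt{e\rho}+C\mathcal Z .$$
The first term on the right is $O(\Xi)$, by integration by parts and (5.1). Since $\tau^2\le\tau\tilde\mu\le1$ and $e\le\rho+q$, Lemma 5.1 and Young's inequality give $\int\tau\tilde\mu\,q\le C\mathcal Z$. We may replace $\tilde g$ by $g$, because $q|g-\tilde g|^2\le Cq\vartheta^2\le C(q-\boldsymbol\xi\cdot\mathbf q)$. This proves the first bound.

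It follows that $\int_{|\mu|>k}e\le C\mathcal Z$. By (5.4), $\int_{|\mu|>k}e|\nabla\mu|\le C(\mathcal D+\mathcal Z)$, which gives the second bound. ∎

In $\mathcal P_\pm$ one expects $M\approx\mp\mu$. The next lemma proves one half of this relation.

**Lemma 5.4.** *Let $z=(\mp\mu-M)^+$ where $\pm c>0$. Then $\int_{\mathcal P}z\,(1+q/\varepsilon)\le C\mathcal Z$.*

*Proof.* Multiply the first identity of (2.2) by $z(-c)^+$ and integrate by parts. The term containing $\nabla(-c)^+$ has a favorable sign, and $\varepsilon\nabla M\cdot\nabla c=-cq^2$. Hence
$$\int_{c<0,\,z>0}\big(|c|z^2+c^2q^2\big)\le\varepsilon\int_{c<0,\,z>0}|c|\,q\,|\nabla\mu| .$$
On $\mathcal I$ we use Young's inequality and $M\ge1$, and on $\mathcal P$ we use (5.4). The set $\{c>0\}$ is treated in the same way. This gives $\int_{\mathcal P\cap\{z>0\}}(z^2+q^2)\le C\varepsilon\mathcal Z$, and the Cauchy–Schwarz inequality concludes the proof. ∎

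Large values of $\mu$ in the bulk are controlled through the balance of stresses. Chen [7] used this balance to bound the mean value of $\mu$.

**Lemma 5.5.** *There is a constant $k_0$ such that $\int_{|\mu|>3k}(-c\mu)^+\le C\mathcal Y$ for $k\ge k_0$.*

*Proof.* We treat the set $\{\mu>3k\}$. The other set is handled by changing the signs of $c$ and $\mu$ and replacing $g$ by $0$. Put
$$\gamma=\omega\Big(\frac{\mu-g}k\Big)^2,\qquad h=\begin{cases}\omega(M),&c<0,\\1,&c\ge0,\end{cases}\qquad\Pi=\gamma\mu(1-c)h\ge0 .$$
By (2.2) and (4.3), the following identity holds when tested with smooth tangential fields:
$$\nabla\Pi+\nabla\cdot(\gamma\mathbf S)=\mathbf f:=\gamma\mu\big[(1-h)\nabla c+(1-c)\nabla h\big]+(1-c)h\nabla(\gamma\mu)+\mathbf S\nabla\gamma .\tag{5.5}$$

The first term of $\mathbf f$ is supported where $c<0$, $M\le2$ and $\mu\ge4$, so it is at most $C\mathbb 1_{\mathcal P}zq/\varepsilon$. The third term and $\gamma\mathbf S$ are controlled by Lemma 5.3. For the second term, note that
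$$|\nabla(\gamma\mu)|\le C\gamma+C\sqrt\gamma\,|\nabla(\mu-g)|.$$
Its integral over $\mathcal I\cup\mathcal P_+$ is $O(\Xi)$ by (5.1). On $\mathcal P_-\cap\{h>0\}$ we have $|\nabla(\mu-g)|\le|\mathbf j|$ and $\gamma h\le\Pi/k$. Altogether,
$$J:=\|\gamma\mathbf S\|_1+\|\mathbf f\|_1\le C\Big(\mathcal Y+\|\Pi\|_1/k+\sqrt{\mathcal D\|\Pi\|_1/k}\Big).\tag{5.6}$$

Let $\overline\Pi$ be the mean of $\Pi$. Testing (5.5) with the gradient of the solution of a Neumann problem gives $|\int(\Pi-\overline\Pi)\psi|\le CJ\|\psi\|_{C^1}$ for $\psi\in C_c^\infty(\Omega)$. Extend $\gamma\mathbf S\in L^2$ and $\mathbf f\in L^1$ by zero, and define
$$\Pi_1=(-\Delta)^{-1}\nabla\cdot(\nabla\cdot(\gamma\mathbf S)-\mathbf f)\quad\text{in }\mathbb R^d.$$
Then $|\int\Pi_1\psi|\le CJ\|\psi\|_{C^1}$. The weak $(1,1)$ bound for Calderón–Zygmund operators gives $|\Omega\cap\{|\Pi_1|>a\}|\le CJ/a$.

The function $\Pi-\overline\Pi-\Pi_1$ is harmonic in $\Omega$. By the mean value property, it is $O(J)$ on $\Omega'=\{r_0/2<|s|<r_0\}$. Since $B$ and $|\mathcal I|$ are small, $|\Omega'\cap\mathcal P_\pm|\ge1/C$. Thus $\overline\Pi\le\Pi+CJ$ on a subset of $\mathcal P_+$ of measure at least $1/C$. By Lemma 5.1 and (5.1),
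$$\|\Pi\|_1\le CJ+C\int_{\mathcal P_+}v\mu^+\le CJ+C\Xi .$$
For large $k$, (5.6) now gives $\|\Pi\|_1\le C\mathcal Y$. Finally, $\mu\le\Pi+2z\mathbb 1_{\mathcal P}$ on $\{c<0,\ \mu>3k\}$. ∎

We can now decompose the mobility. Set
$$m_\pm=\min\{(\mp\mu)^+,\,2M,\,3k\}.$$
By (4.3), $m_\pm^2\in W^{1,1}(\Omega)$.

**Theorem 5.6.** *For $k\ge k_0$,*
$$\int_{\mathcal I}\Big(|q-M|+\frac{|\mathbf q-M\boldsymbol\xi|^2}M+M\vartheta^2\Big)+\varepsilon\int|q^2-M^2|+\sum_\pm\int_{\mathcal P_\pm}|M-m_\pm|\le C\mathcal Y,\tag{5.7}$$
*and*
$$\begin{aligned}&\Big\|\mathbb 1_{\mathcal P_-}M\nabla(\mu-g)-\tfrac{1-c}2m_-\nabla(m_--g)\Big\|_1\\&\qquad+\Big\|\mathbb 1_{\mathcal P_+}M\nabla\mu+\tfrac{1+c}2m_+\nabla m_+\Big\|_1\le C\big(\mathcal Y+\sqrt{\mathcal D\mathcal Y}\big)+C_k\Xi .\end{aligned}\tag{5.8}$$

*Proof.* Integrate (2.3) over $\Omega$, using its first form on $\mathcal P$ and its second form on $\mathcal I$:
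$$\int_{\mathcal I}\big(c^2+\tfrac v2\big)(M-q)+\int_{\mathcal P}(c\mu+c^2M)=-\int_{\mathcal I}(c\mu+bq)+\frac\varepsilon2\int_{\mathcal I}(q-M)^2+\frac\varepsilon2\int_{\mathcal P}q^2 .$$
The right-hand side is at most $C\mathcal Y$, by Lemmas 5.1 and 5.5, (5.1) and (5.2). On $\mathcal P_\pm$ we have $c\mu+c^2M=|c|(M\pm\mu)+O(e)$. By Lemmas 5.1 and 5.4, the negative parts of both integrands on the left have integrals $O(\mathcal Z)$. Therefore
$$\int_{\mathcal I}|q-M|+\sum_\pm\int_{\mathcal P_\pm}|M\pm\mu|\le C\mathcal Y .$$
With Lemma 5.5, this bounds the last sum in (5.7). The other terms follow from Lemmas 5.1 and 5.2 and the relations
$$\frac{|\mathbf q-M\boldsymbol\xi|^2}M+(1-|\boldsymbol\xi|^2)M=\frac{(q-M)^2}M+2(q-\boldsymbol\xi\cdot\mathbf q),$$
$$\varepsilon|q^2-M^2|\le\min\{4e,\ 2|q-M|+4\rho\}.$$

We prove (5.8) for $m=m_-$; the other case is the same with $g$ replaced by $0$. On $\mathcal I$ we have $|\nabla m|\le|\nabla\mu|$, so this set contributes at most $C_k\Xi$ by (5.1). On $\mathcal P$ we have $|\frac{1-c}2-\mathbb 1_{\mathcal P_-}|\le v$ and
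$$v\,m\,|\nabla(m-g)|\le C_k(v+v|\nabla\mu|+q).$$
Replacing $\frac{1-c}2$ by $\mathbb 1_{\mathcal P_-}$ therefore costs at most $C_k\Xi$.

It remains to estimate $M\nabla(\mu-g)-m\nabla(m-g)$ on $\mathcal P_-$. Where $m=\mu$, it is bounded by $|M-m|^{1/2}|\mathbf j|$, since $|M-m|\le M$. On the remaining set $\mathcal O$, either $\mu<0$, or $m=2M<\mu$, or $m=3k<\mu$. In each case $M\le|M-m|+\mu\mathbb 1_{\mu>3k}$, so $\int_{\mathcal O}M\le C\mathcal Y$. On $\mathcal O$ the difference is at most $\sqrt M|\mathbf j|+CM+Czq/\varepsilon$, and Lemma 5.4 completes the proof. ∎

## 6. Error analysis

The main result is the following.

**Theorem 6.1.** *Let $(\Gamma,\bar{\mathbf u})$ be a comparison flow on $[0,T]$. There are constants $C,\delta_0>0$, independent of $\varepsilon$, with the following property. Let $(c,\mathbf u)$ be any weak solution of (2.1), and set*
$$\delta(t)=\varepsilon^{1/4}+\|c^0-\chi(0)\|_1+\big|E(c^0)-2\sigma|\Gamma(0)|\big|+\|\mathbf u^0-\bar{\mathbf u}(0)\|^2+\int_0^t\mathrm{res}^2 .$$
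*If $t\in[0,T]$ and $\delta(t)\le\delta_0$, then*
$$\begin{aligned}&\|c(t)-\chi(t)\|_1^2+\big|E(c(t))-2\sigma|\Gamma(t)|\big|^2\\&\qquad+\|\mathbf u(t)-\bar{\mathbf u}(t)\|^2+\int_0^t\|\nabla(\mathbf u-\bar{\mathbf u})\|^2\le C\,\delta(t)^{\alpha(t)},\end{aligned}\tag{6.1}$$
*where $\alpha(t)=1$ if $d=2$ and $\alpha(t)=\exp(-Ct)$ if $d=3$.*

**Remark 6.2.** Suppose that the comparison flow solves (3.1). For $c^0=\tanh(\vartheta/(\sqrt2\varepsilon))$ and $\mathbf u^0=\bar{\mathbf u}(0)$, the errors of $c$ in $L^1$ and of $\mathbf u$ in $L^2$ are $O(\varepsilon^{\alpha(T)/8})$ on all of $[0,T]$. The bulk mobility of these data is exponentially small, so the bulk flux in (3.1b) is created by the dynamics.

**Remark 6.3.** As in [3, 4], the existence of a smooth solution of the limit problem is a hypothesis in Remark 6.2. It is not needed in Theorem 6.1 or in Section 7.

**Proof outline.** The proof has four steps.

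- (i) The dissipation is compared with the work done by the field $\mathbf X_0$ (Lemma 6.4).
- (ii) This work is linearized around $\Gamma$, and the first order terms cancel (Lemma 6.5).
- (iii) The evolution of $\|c-\chi\|_*$ is estimated, since this norm is needed for coercivity (Lemma 6.6).
- (iv) A continuation argument closes the estimate.

In Sections 6.1 and 6.2, the time is fixed, $k\ge k_0$, and $y$ and $\ell$ are as in Lemma 3.2(c). We write $\mathbf w=\mathbf u-\bar{\mathbf u}$. A quantity is called *negligible* if its absolute value is at most
$$Ck^{-1/2}\mathcal D+C_k(\Xi+\ell^2).$$
By Young's inequality, $C\mathcal Y$, $C\sqrt{\mathcal D\mathcal Y}$, $C_k\mathcal Z$, $C_ky$ and $C_k\sqrt{\mathcal Dy}$ are negligible.

### 6.1. The dissipation inequality (Step (i))

Equation (2.1a) will be tested with $g$ and two correctors. The first corrector removes the normal derivative $g_n=\boldsymbol\xi\cdot\nabla g$ inside the layer. It is a truncation of the entropy of [9]:
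$$G(0)=G'(0)=0,\qquad G''(c)=\sqrt2\,\varepsilon\,v^{-1}\mathbb 1_{v>\varepsilon^{1/4}} .$$
It satisfies $\nabla G'(c)=\mathbb 1_{\mathcal I}\,\mathbf q/M$ and $|G|+|G'|\le C\varepsilon^{3/4}$.

The second corrector makes the test function harmonic inside the drops, away from $\Gamma$. Let $\Delta\varphi_0=-\Delta g$ in $\Omega_+$, with $\varphi_0=0$ on $\Gamma$. Let $\varphi$ be the product of $\varphi_0$ and a smooth function of $s/\ell$ that equals $0$ for $s\le\ell$ and $1$ for $s\ge2\ell$. Since $\Delta g=-|\nabla g|^2/g\le0$ in $\Omega_-$,
$$|\varphi|\le C|\vartheta|,\qquad|\nabla\varphi|\le C\mathbb 1_{s>\ell},\qquad\Delta(g+\varphi)\le C\ell^{-1}\mathbb 1_{0<s<2\ell}.\tag{6.2}$$
Define
$$\mathcal Q=-\int M\nabla\mu\cdot\big(\nabla\mu-\nabla(g+\varphi)+g_n\nabla G'(c)\big),\qquad\mathcal D_1=\int\frac{1-c}{4g}(m_--g)^2|\nabla g|^2 .$$

**Lemma 6.4.** *Up to a negligible term,*
$$\mathcal Q\le-\mathcal D-\mathcal D_1-\int(\mu-g)\,\mathbf X_0\cdot\nabla c .$$

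*Proof.* We first discard the term with $\nabla\varphi$ on $\mathcal O=(\mathcal I\cup\mathcal P_-)\cap\{s>\ell\}$. By Lemmas 5.1 and 3.2(c),
$$\int_{s>\ell}q\le C\Xi+\sqrt2\int(1-c)\,\nabla\cdot\big(\omega(2s/\ell)\boldsymbol\xi\big)\le C(\Xi+y).$$
Also $|\mathcal P_-\cap\{s>\ell\}|\le Cy$, so (5.7) gives $\int_{\mathcal O}M\le C\mathcal Y+C_ky$. Thus $\int_{\mathcal O}M|\nabla\mu|$ is negligible. We now treat the three regions in turn.

*The layer.* Let $\mathbf W=\nabla g-g_n\mathbf q/M$. Since $\mathbf A\mathbf q\cdot\mathbf q=0$, the integrand on $\mathcal I$ is
$$-(M\nabla\mu-\mathbf A\mathbf q)\cdot(\nabla\mu-\mathbf W)-\mathbf A\mathbf q\cdot\nabla(\mu-g).$$
We have $\nabla g-g_n\boldsymbol\xi=\nabla\tilde g+O(|\vartheta|)$. Hence (3.2) and (5.7) give
$$\int_{\mathcal I}M\big(|\mathbf W-\nabla\tilde g|^2+|\mathbf A\mathbf q/M-\nabla\tilde g|^2\big)\le C\mathcal Y .$$
By (5.4), the integral of $\mathbf A\mathbf q\cdot\nabla(\mu-g)$ may be extended from $\mathcal I$ to $\Omega$, and it can then be integrated by parts using (3.2). Up to negligible terms, the layer contributes
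$$-\int_{\mathcal I}|\mathbf j|^2-\sqrt2\int(\mu-g)\,\mathbf Z\cdot\nabla c .\tag{6.3}$$

*The outer phase.* The integrand on $\mathcal P_-$ is $-|\mathbf j|^2-M\nabla g\cdot\nabla(\mu-g)$. Let $\eta=m_--g$. By (5.8), the integral of the second term may be replaced by
$$-\int\tfrac{1-c}2m_-\nabla g\cdot\nabla\eta=-\frac12\int\Big(g\eta+\frac{\eta^2}2\Big)\nabla g\cdot\nabla c+\int\tfrac{1-c}2\Big(\eta\,\nabla\cdot(g\nabla g)+\frac{\eta^2}2\Delta g\Big).$$
Here we integrated by parts, noting that $2g\eta+\eta^2=m_-^2-g^2\in W^{1,1}$. Since $g\Delta g=\nabla\cdot(g\nabla g)-|\nabla g|^2$, the last integral is at most $-\mathcal D_1+C_kB$ by (3.3).

Because $g$ has a positive lower bound,
$$\eta^2+m_+^2+\big|\mu-m_--\omega(|\mu|/k)\mu\big|\le C_k\big(\min(1,|\mu-g|^2)+\mathbb 1_{\mathcal P}\big).\tag{6.4}$$
By Lemmas 5.1 and 5.3, the integral of (6.4) against $q$ is negligible. So is $\int\omega(|\mu|/k)\mu\,g\nabla g\cdot\nabla c$, by (4.4) and Lemma 5.3. Up to negligible terms, the outer phase contributes
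$$-\int_{\mathcal P_-}|\mathbf j|^2-\mathcal D_1-\frac12\int(\mu-g)\,g\nabla g\cdot\nabla c .\tag{6.5}$$

*The drops.* The integrand on $\mathcal P_+$ is $-|\mathbf j|^2+M\nabla\mu\cdot\nabla(g+\varphi)$. By (5.8), the integral of the second term may be replaced by
$$\frac14\int m_+^2\big(\nabla c\cdot\nabla(g+\varphi)+(1+c)\Delta(g+\varphi)\big).$$
The first part is negligible by (6.4). By (6.2), the second part is at most $CN$, where
$$N=\ell^{-1}\int_{|s|<2\ell}\psi,\qquad\psi=(1+c)m_+^2.$$
On almost every normal line,
$$\sup_{|s|<2\ell}\psi\le\ell^{-1}\int_{-2\ell}^{-\ell}\psi\,ds+\int_{-2\ell}^{2\ell}|\nabla\psi|\,ds .$$
Integrate this over $\Gamma$ and use Lemma 3.2(c), (6.4) and (5.8). Up to negligible terms, $N\le C\int_{\mathcal P_+\cap\{|s|<2\ell\}}\sqrt M|\mathbf j|$. By (5.7), the integral of $M$ over this set is at most $C\mathcal Y+C\ell\sqrt N$. Hence, up to negligible terms,
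$$N\le C\sqrt{\mathcal D\ell}\,N^{1/4}\le k^{-1/2}\mathcal D+\tfrac12N+Ck\ell^2 .$$
So $N$ is negligible, and the drops contribute at most $-\int_{\mathcal P_+}|\mathbf j|^2$ plus a negligible term. Adding (6.3) and (6.5) proves the lemma. ∎

### 6.2. Intermediate results (Steps (ii) and (iii))

**Lemma 6.5.** *We have*
$$\mathcal L:=-\int(\mu-g)\,\mathbf X\cdot\nabla c-\int(c-\chi)\,\partial_tg=O(\mathcal Y+B+\mathrm{res}^2).$$

*Proof.* Let $\mathbf E$ be the symmetric part of $\nabla\mathbf X$, and let $\mathbf N=2\mathbf E\boldsymbol\xi-(\boldsymbol\xi\cdot\mathbf E\boldsymbol\xi)\boldsymbol\xi$, which is Lipschitz. Expanding around $\mathbf q=M\boldsymbol\xi$ and using (3.3)–(3.5), we find
$$\mathbf S:\nabla\mathbf X=-\sigma\mathbf N\cdot\nabla\hat c+O\big(\rho+\varepsilon|q^2-M^2|\big).$$
Put $\Lambda=\nabla\cdot(\sigma\mathbf N-g\mathbf X)-\partial_tg$. By (4.4), (5.7) and $\|\hat c-c\|_1\le C\sqrt\varepsilon$,
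$$\mathcal L=-2\int_\Gamma(\sigma\mathbf N-g\mathbf X)\cdot\mathbf n+\int(c-\chi)\Lambda+O(\mathcal Y).$$
The surface term equals $2\sigma\int_\Gamma(\operatorname{div}_\Gamma\mathbf X+H\mathbf X\cdot\mathbf n)$, which is zero.

To evaluate $\Lambda$ on either side of $\Gamma$, let $D_t=\partial_t+\mathbf X\cdot\nabla$ and $\beta=D_ts$. Then $\mathbf n\cdot\nabla\beta=\mathbf n\cdot\mathbf E\mathbf n$ near $\Gamma$, and $\beta=\mathbf X\cdot\mathbf n-V$ on $\Gamma$. Since $\nabla\cdot\mathbf X$ vanishes to second order on $\Gamma$, we have there
$$D_t\Delta s+\nabla\cdot(2\mathbf E\mathbf n)=\Delta\beta=\Delta_\Gamma\beta+\nabla\cdot\big((\mathbf n\cdot\mathbf E\mathbf n)\mathbf n\big).$$
Thus $\Lambda=\sigma\Delta_\Gamma\beta-D_t(g+\sigma\Delta s)$ on $\Gamma$. The function $g+\sigma\Delta s$ is a smooth multiple of $s$, so (3.3) gives $|\Lambda|\le C(\mathrm{res}+|\vartheta|)$ in $\Omega$. Lemma 3.2(a) concludes the proof. ∎

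**Lemma 6.6.** *With $\Theta=\Xi+\mathcal D+\mathcal D_1$,*
$$\frac d{dt}\|c-\chi\|_*^2\le C_k\|c-\chi\|_*\big(\sqrt B+\|\mathbf w\|+\mathrm{res}+\sqrt\Theta+\Theta\big).$$

*Proof.* Let $\psi\in H^3(\Omega)$ be the Riesz representative of $c-\chi$, so that $\|\psi\|_{C^1}\le C\|c-\chi\|_*$. Then
$$\frac12\frac d{dt}\|c-\chi\|_*^2=\int(c\mathbf u-M\nabla\mu)\cdot\nabla\psi+2\int_\Gamma V\psi .$$
The tangential field $\mathbf Y=\mathbf A\mathbf q+\frac{1-c}2g\nabla g$ has divergence $-\mathbf X_0\cdot\nabla c+\frac{1-c}2\nabla\cdot(g\nabla g)$. By (3.3), the right-hand side above therefore equals
$$\int(c-\chi)\nabla\cdot(\psi\mathbf X)+\int(c\mathbf w+\mathbf Y-M\nabla\mu)\cdot\nabla\psi+O\big((B+\mathrm{res})\|\psi\|_\infty\big).$$
By Lemma 3.2(a), it suffices to show that $\|\mathbf Y-M\nabla\mu\|_1\le C_k(\sqrt\Theta+\Theta)$. This norm is at most
$$\int\sqrt M|\mathbf j|+\int_{\mathcal I}|M\nabla\tilde g-\mathbf A\mathbf q|+C\int_{\mathcal P}q+\int\big|\mathbb 1_{\mathcal P_-}M-\tfrac{1-c}2g\big||\nabla g| .$$
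Lemma 5.1 and (5.7) give $\int M\le C_k+C\mathcal Y$. The first three terms are therefore bounded by $C_k(1+\mathcal Y)^{1/2}(\mathcal D+\mathcal Y)^{1/2}$. Inserting $m_-$, we bound the last term by $C_k\mathcal Y+C\sqrt{\mathcal D_1}$. Since $\mathcal Y\le C\Theta$, the claim follows. ∎

### 6.3. Proof of Theorem 6.1 (Step (iv))

Fix $t_1$ with $\delta=\delta(t_1)\le\delta_0$. By (4.1), $E(c)$, $\|\mathbf u\|$ and $\int_0^TD$ are bounded. For a constant $C_2\ge1$ chosen below, let
$$y'=C_2\lambda(y),\qquad y(0)=2C_2\delta,\qquad\ell=C_1\sqrt{\lambda(y)} .$$
Explicitly, $y=y(0)\exp(C_2t)$ for $d=2$ and $y=y(0)^{\exp(-C_2t)}$ for $d=3$. The constant $\delta_0$ is chosen last, so that $y$ is small and $|\ell'|\le1$ on $[0,T]$. In particular, $|\partial_t\varphi|\le C\mathbb 1_{s>\ell}$.

Define the absolutely continuous function
$$\begin{aligned}\mathcal E(t)={}&F^0-\int_0^t\big(\nu\|\nabla\mathbf u\|^2+D\big)-\int\mathbf u\cdot\bar{\mathbf u}+\tfrac12\|\bar{\mathbf u}\|^2-2\sigma|\Gamma|\\&-\int(g+\varphi)(c-\chi)+\int g_nG(c)+C_3\|c-\chi\|_*^2 .\end{aligned}$$
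By the definition of $R$,
$$E(c)-2\sigma|\Gamma|=R-\sigma\int(\hat c-\chi)\,\nabla\cdot\boldsymbol\xi.\tag{6.6}$$
Moreover, $\sigma\nabla\cdot\boldsymbol\xi+g+\varphi=O(|\vartheta|)$. Hence (4.1) gives
$$\mathcal E\ge\tfrac12\|\mathbf w\|^2+R+C_3\|c-\chi\|_*^2-C(B+\sqrt\varepsilon).$$
By Lemma 3.2(b), we can fix $C_3$ and $C_4$, independent of $\ell$, such that
$$\|\mathbf w\|^2+R+B+\|c-\chi\|_*^2+\varepsilon^{1/4}\le C_4(\mathcal E+\varepsilon^{1/4}).\tag{6.7}$$
Also $\mathcal E(0)\le C\delta$.

Suppose that the right-hand side of (6.7) is at most $y$ on $[0,t]$, where $t\le t_1$. Then the preceding lemmas apply at almost every time in $[0,t]$. Test (2.1a) with $g+\varphi-g_nG'(c)$, (2.1c) with $\bar{\mathbf u}$, and (3.1c) with $\mathbf w$. Using
$$2\sigma\frac d{dt}|\Gamma|=-2\int_\Gamma gV=\frac d{dt}\int g\chi-\int\chi\,\partial_tg ,$$
we obtain
$$\mathcal E'=\mathcal Q-\nu\|\nabla\mathbf w\|^2-\int(\mu-g)\,\bar{\mathbf u}\cdot\nabla c-\int(c-\chi)\partial_tg+C_3\frac d{dt}\|c-\chi\|_*^2+\mathcal T,$$
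where
$$\begin{aligned}\mathcal T={}&-\int(\mathbf w\cdot\nabla\bar{\mathbf u})\cdot\mathbf w-\int(c-\chi)(\mathbf w\cdot\nabla g+\partial_t\varphi+\mathbf u\cdot\nabla\varphi)\\&+\int G(c)(\partial_tg_n+\mathbf u\cdot\nabla g_n)-\int G'(c)M\nabla\mu\cdot\nabla g_n+O(\mathrm{res}\,\|\nabla\mathbf w\|).\end{aligned}$$
Lemma 3.2(a), Lemma 3.2(c) and (4.6) give
$$|\mathcal T|\le\tfrac\nu2\|\nabla\mathbf w\|^2+C(\Xi+y+\mathrm{res}^2).$$

Now apply Lemmas 6.4 and 6.5, and fix $k$ so large that the negligible terms use at most $\mathcal D/2$. Then apply Lemma 6.6, in which the factor $\|c-\chi\|_*\le\sqrt y$ is small. The result is
$$\mathcal E'+\tfrac\nu2\|\nabla\mathbf w\|^2\le C\big(\lambda(y)+\mathrm{res}^2+\varepsilon^{1/4}D\big).$$
After integration, for a constant $C_5$ independent of $C_2$,
$$C_4\Big(\mathcal E(t)+\varepsilon^{1/4}+\frac\nu2\int_0^t\|\nabla\mathbf w\|^2\Big)\le C_5\delta+C_5\int_0^t\lambda(y).$$
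With $C_2=C_5$, the right-hand side is strictly less than $y(t)$. By continuity, the supposition holds up to $t_1$. Estimate (6.1) follows from the last inequality, (6.6), (6.7) and Lemma 3.2(a). ∎

## 7. Ostwald ripening

Two spherical drops at rest form an equilibrium of two-phase flow with surface tension, with or without surface diffusion. We show that (2.1) does not preserve this state in the limit $\varepsilon\to0$.

Let $\Omega_+(0)=B_1\cup B_2$ consist of two balls of radii $a_1<a_2$, with disjoint closures in $\Omega$. Let $\mathrm{Cap}>0$ be the Dirichlet integral of the harmonic function in $\Omega_-(0)$ that equals $1$ on $\partial B_1$, equals $0$ on $\partial B_2$, and has a tangential gradient. Fix an open set $\mathcal O\subset\Omega$ that contains $\overline{B_1}$ and has positive distance from $B_2$.

**Corollary 7.1.** *Let $(c_\varepsilon,\mathbf u_\varepsilon)$ be weak solutions with $c^0_\varepsilon\to\chi(0)$ in $L^1$, $E(c_\varepsilon^0)\to2\sigma|\Gamma(0)|$ and $\mathbf u_\varepsilon^0\to0$ in $L^2$. Then, for all small $t>0$,*
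$$\limsup_{\varepsilon\to0}\bigg|\int_{\mathcal O}\frac{1+c_\varepsilon(t)}2-|B_1|+\frac{(d-1)^2}{18}\Big(\frac1{a_1^2}-\frac1{a_2^2}\Big)\mathrm{Cap}\;t\,\bigg|\le Ct^{3/2}.$$

*Proof.* At $t=0$ we have $g=\sigma(d-1)/a_i$ on $\partial B_i$. Let $V^0=\frac14\partial_{\mathbf n}(g^2)$ at that time, and put
$$\Gamma(t)=\{x+tV^0(x)\mathbf n(x):x\in\Gamma(0)\},\qquad\bar{\mathbf u}=0 .$$
This is a comparison flow on a short interval. The defect in (3.1b) is smooth and vanishes at $t=0$. The function $g$ is constant up to $O(t)$ on each component of $\Gamma(t)$, and solenoidal fields have zero flux through each component. Hence $\mathrm{res}(t)\le Ct$.

Since $t^{-Ct}$ is bounded, Theorem 6.1 gives
$$\limsup_{\varepsilon\to0}\|c_\varepsilon(t)-\chi(t)\|_1\le Ct^{3\alpha(t)/2}\le Ct^{3/2}.$$
The volume of $\Omega_+(t)\cap\mathcal O$ is $|B_1|-t\int_{\partial B_1}V^0+O(t^2)$. Finally, Green's formula gives
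$$\int_{\partial B_1}V^0=\tfrac14\sigma^2(d-1)^2(a_1^{-2}-a_2^{-2})\,\mathrm{Cap},$$
and $\sigma^2=2/9$. ∎

## 8. Conclusion

For mean convex drops, the CHNS system with the Ginzburg–Landau potential and the mobility $\varepsilon^{-1}(1-c^2)$ converges to two-phase flow with both surface diffusion and a one-sided bulk flux. Mass transfer between drops is therefore a property of the model, which refining the mesh or thinning the interface does not remove on this time scale. Corollary 7.1 gives an exact rate against which computations can be checked. The exponents in Theorem 6.1 are not expected to be optimal. Interfaces whose mean curvature changes sign, and error bounds for fully discrete schemes, are not treated here.

## Appendix A. Proof of Lemma 3.2

For $x\in\Gamma$, integrals in $r$ are taken along $x+r\mathbf n(x)$, $|r|<r_0$.

*Proof of (a).* On each line, $(\int|c-\chi|\,dr)^2\le C\int|r||c-\chi|\,dr$ and $\sup_r f^2\le C\int(f^2+|\nabla f|^2)\,dr$. Outside the tube, $|c-\chi|^2\le C|\vartheta||c-\chi|$. Apply the Cauchy–Schwarz inequality.

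*A height function.* Put $v_\Gamma=\int v\,dr$ and $\rho_\Gamma=v_\Gamma+\int\rho\,dr$. Then
$$\int_\Gamma v_\Gamma\le C\sqrt\varepsilon,\qquad\int_\Gamma\rho_\Gamma\le C(R+\sqrt\varepsilon).$$
Given $a\le r_0/2$, let $\zeta_a$ be a smooth even cutoff that equals $1$ on $[-a,a]$ and is supported in $[-2a,2a]$. Define $h=\int\zeta_a(r)(\hat c-\chi)\,dr$.

By (3.4), $\int e\,dr\le C+\rho_\Gamma$, and the derivatives of $\hat c$ orthogonal to $\mathbf n$ are $O(\sqrt{e\rho})$. Hence
$$|h|\le C,\qquad|\nabla_\Gamma h|\le C(\sqrt{\rho_\Gamma}+\rho_\Gamma).\tag{A.1}$$

Call a line *good* if $\rho_\Gamma<\sigma$. Since $\sigma(-\partial_r\hat c)^+\le\rho$, the function $c$ cannot descend from $\frac12$ to $-\frac12$ along a good line. Let $r_*$ be the first point where $c\ge\frac12$, or $r_0$ if there is none. On good lines we then have
$$|c-\operatorname{sign}(r-r_*)|\le2v,\qquad\min(|r_*|,a)\le|h|+Cv_\Gamma .\tag{A.2}$$

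*Proof of (b).* Using (A.2) on good lines and $|c-\chi|\le2$ on the others, we get
$$\int_{|s|<a}|\vartheta||c-\chi|\le C\int_\Gamma h^2+Ca^2R+C\sqrt\varepsilon .$$
For every $\beta>0$,
$$\int_\Gamma h^2\le\beta\int_\Gamma|\nabla_\Gamma(h|h|)|+C_\beta\|h\|^2_{H^{-3}(\Gamma)} .$$
This follows by contradiction from the compact embedding of $W^{1,1}(\Gamma)$ in $L^1(\Gamma)$, since convergence of $h|h|$ in $L^1$ implies convergence of $h$ in $L^2$. Pulling back to $\Gamma(0)$ makes the constant uniform in time.

By (A.1), $|\nabla_\Gamma(h|h|)|\le C(h^2+\rho_\Gamma)$. Also $\|h\|_{H^{-3}(\Gamma)}\le C_a\|\hat c-\chi\|_*$. For small $a$ and $\beta$, the set $\{|s|<a\}$ therefore contributes to $B$ at most
$$\tfrac\kappa4R+C_\kappa(\|c-\chi\|_*^2+\sqrt\varepsilon).$$

The rest of $\Omega$ contributes at most $C\sqrt\varepsilon+C\mathcal V$, where $\mathcal V=|\{|s|>a,\ c\chi<0\}|\le C_aB$. The Sobolev inequality in $W^{1,1}(\Omega)$, applied to $(1-\zeta_{a/2}(s))|\hat c-\chi|$, gives $\mathcal V^{1-1/d}\le C_a(R+B)$. Thus
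$$\mathcal V\le C_aB^{1/d}(R+B),$$
which proves (b) when $B$ is below a threshold depending on $\kappa$. Above that threshold, $B\le C_\kappa B^2\le C_\kappa\|c-\chi\|_*^2$, because $B=-\int\vartheta(c-\chi)$.

*Proof of (c).* Take $a=r_0/2$. By (A.2), we have $|c-\chi|\le2v$ for $|r|>\ell/2$ on every good line with $|h|\le\ell/4$ and $Cv_\Gamma\le\ell/4$. The lines that are not good or that violate the last condition have measure at most $C(R+\sqrt\varepsilon/\ell)\le Cy$. The set $\{|s|>r_0\}$ contributes at most $CB$. It therefore suffices to show that $|\{|h|>\ell/4\}|\le Cy$.

By (a), $\int_\Gamma|h|\le C\sqrt y$. If $d=2$, (A.1) gives $|h|\le C\sqrt y$, and the set is empty for large $C_1$.

If $d=3$, let $\mathcal Kf(x)=\int_\Gamma f(x')|x-x'|^{-1}dx'$. Then (A.1) gives
$$|h|\le C\big(\sqrt y+\mathcal K\sqrt{\rho_\Gamma}+\mathcal K\rho_\Gamma\big).$$
The operator $\mathcal K$ maps $L^1(\Gamma)$ to weak $L^2(\Gamma)$ [15]. It maps $L^2(\Gamma)$ to $L^j(\Gamma)$ with norm at most $C\sqrt j$ [14, Lemma 7.12]. With $j=\ln(1/y)$ and $C_1$ large,
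$$|\{|h|>\ell/4\}|\le\big(C\sqrt{jy}/\ell\big)^j+Cy^2/\ell^2\le Cy .$$
∎

## References

1. H. Abels, D. Depner and H. Garcke, *On an incompressible Navier–Stokes/Cahn–Hilliard system with degenerate mobility*, Ann. Inst. H. Poincaré C 30 (2013).
2. H. Abels, M. Fei, Y. Liu and M. Moser, *Higher order convergence for the sharp interface limit of 3D Navier–Stokes/Allen–Cahn systems*, arXiv:2606.30532.
3. H. Abels and A. Marquardt, *Sharp interface limit of a Stokes/Cahn–Hilliard system, Part I: Convergence result*, arXiv:2003.03139.
4. N. Alikakos, P. Bates and X. Chen, *Convergence of the Cahn–Hilliard equation to the Hele-Shaw model*, Arch. Rational Mech. Anal. 128 (1994).
5. F. Bernis, *Integral inequalities with applications to nonlinear degenerate parabolic equations*, in Nonlinear Problems in Applied Mathematics, SIAM, 1996.
6. J. Cahn, C. Elliott and A. Novick-Cohen, *The Cahn–Hilliard equation with a concentration dependent mobility: motion by minus the Laplacian of the mean curvature*, European J. Appl. Math. 7 (1996).
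7. X. Chen, *Global asymptotic limit of solutions of the Cahn–Hilliard equation*, J. Differential Geom. 44 (1996).
8. S. Dai and Q. Du, *Coarsening mechanism for systems governed by the Cahn–Hilliard equation with degenerate diffusion mobility*, Multiscale Model. Simul. 12 (2014).
9. C. Elliott and H. Garcke, *On the Cahn–Hilliard equation with degenerate mobility*, SIAM J. Math. Anal. 27 (1996).
10. J. Fischer and S. Hensel, *Weak–strong uniqueness for the Navier–Stokes equation for two fluids with surface tension*, Arch. Ration. Mech. Anal. 236 (2020).
11. J. Fischer, T. Laux and T. Simon, *Convergence rates of the Allen–Cahn equation to mean curvature flow: a short proof based on relative entropies*, SIAM J. Math. Anal. 52 (2020).
12. F. Frank, C. Liu, F. Alpak and B. Riviere, *A finite volume/discontinuous Galerkin method for the advective Cahn–Hilliard equation with degenerate mobility on porous domains stemming from micro-CT imaging*, Comput. Geosci. 22 (2018).
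13. H. Gao, X. Li and X. Li, *Optimal error estimates with polynomial dependence on $\epsilon^{-1}$ for mixed finite element methods of the Cahn–Hilliard–Navier–Stokes system*, arXiv:2611.06174.
14. D. Gilbarg and N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.
15. L. Grafakos, *Modern Fourier Analysis*, Springer, 2014.
16. P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.
17. J. K. Gunnarsson and R. Klöfkorn, *A discontinuous Galerkin scheme for the Cahn–Hilliard equations with discrete maximum principle for arbitrary polynomial order*, arXiv:2604.00988.
18. M. Kroemer and T. Laux, *The Hele-Shaw flow as the sharp interface limit of the Cahn–Hilliard equation with disparate mobilities*, Comm. Partial Differential Equations 47 (2022).
19. M. Kroemer and T. Laux, *A uniqueness and stability principle for surface diffusion*, arXiv:2212.12487.
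20. A. A. Lee, A. Münch and E. Süli, *Sharp-interface limits of the Cahn–Hilliard equation with degenerate mobility*, SIAM J. Appl. Math. 76 (2016).
21. C. Liu, R. Masri and B. Riviere, *Convergence of a decoupled splitting scheme for the Cahn–Hilliard–Navier–Stokes system*, arXiv:2210.05625.
22. L. Modica, *A gradient bound and a Liouville theorem for nonlinear Poisson equations*, Comm. Pure Appl. Math. 38 (1985).
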